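\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\PSL}{\mathrm{PSL}(2,\R)}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}
\newtheorem*{notation}{\bf Notation}
\numberwithin{equation}{section}

\title[Minimality in non-zero degree]{Minimality of quasiperiodic cocycles of non-zero degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a quasiperiodic $\SL$ cocycle which is not homotopic to a constant can have a non-minimal projective action, even if it is $C^\infty$ and the frequency is Diophantine. This answers a question of Avila and Krikorian. We also determine, for each $0\le r\le\infty$, exactly which irrational rotations of the circle carry a $C^r$ example. In terms of the exponential rate $\beta$ of rational approximation, there is no condition for $r=0$, the condition is $\beta<\infty$ for $0<r<\infty$, and it is $\beta=0$ for $r=\infty$.
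\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$, and let $\PP=\R/\pi\Z$ be the circle of lines in the plane. An irrational number $\alpha$ and a continuous map $A:\T\to\SL$ define a \emph{quasiperiodic cocycle}. Its \emph{projective action} is the homeomorphism
\[
F:\T\times\PP\to\T\times\PP,\qquad F(x,y)=(x+\alpha,A(x)y).
\]
The \emph{degree} of the cocycle is the integer $d$ for which $A$ is homotopic to the rotation by $2\pi dx$.

The topological dynamics of $F$ depends strongly on the degree. If $d=0$, there may be invariant curves, or more complicated proper minimal sets \cite{He}. If $d\ne0$, then $F$ is homotopic to a power of a Dehn twist and no continuous graph is invariant. In this case $F$ is transitive and has exactly one minimal set; see \cite[Appendix B]{AK}, \cite[Proposition 4.2]{BCJL} and \cite[\S6.2]{HP}.

Avila and Krikorian proved that this minimal set is the whole torus when $A$ is $C^{1+\eps}$ and \emph{premonotonic}. This means that some iterate is $C^1$ conjugate to a cocycle which turns every direction at non-zero speed as $x$ varies. They asked whether every cocycle not homotopic to a constant acts minimally, possibly under a smoothness assumption \cite[\S3.3]{AK}. Xia and Xu have recently identified the analytic premonotonic cocycles as those with acceleration $|d|$ \cite{XX}. Minimality is also known for certain strongly hyperbolic families \cite{Bj,Ja}. In the other direction, B\'eguin, Crovisier, J\"ager and Le Roux built fibred homeomorphisms of the torus which are transitive and not minimal \cite{BCJL}, but their construction gives neither projective fibre maps nor smoothness.

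We show that the answer is negative, and that its dependence on smoothness is governed by the number
\[
\beta(\alpha)=\limsup_{n\to\infty}\,-\frac1n\log\|n\alpha\|\in[0,\infty],
\]
where $\|n\alpha\|$ is the distance from $n\alpha$ to $\Z$.

\begin{thm}\label{main}
Let $\alpha$ be irrational, $d\neq0$ and $0\le r\le\infty$. There is a $C^r$ cocycle of degree $d$ over $\alpha$ with non-minimal projective action if and only if
\begin{itemize}
\item $r=0$, or
\item $0<r<\infty$ and $\beta(\alpha)<\infty$, or
\item $r=\infty$ and $\beta(\alpha)=0$.
\end{itemize}
\end{thm}

In particular, there are $C^\infty$ examples over every Diophantine rotation. When $0<\beta(\alpha)<\infty$, there are examples with any finite number of derivatives, but none with infinitely many.

The examples are finite covers of those in the next statement.

\begin{thm}\label{example}
In each of the three cases above, there is a $C^r$ map $A:\T\to\PSL$, homotopic to the rotation by $\pi x$, whose projective action over $\alpha$ has a full orbit in $\T\times[0,\pi/2]$.
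\end{thm}

The converse consists of two results. We write $L$ for the Lyapunov exponent of the cocycle.

\begin{thm}\label{holder}
If $A$ is $\gamma$-H\"older, $0<\gamma\le1$, has non-zero degree, and $\gamma\beta(\alpha)>8L$, then $F$ is minimal.
\end{thm}

\begin{thm}\label{smooth}
If $A$ is $C^\infty$, has non-zero degree, and $\beta(\alpha)>0$, then $F$ is minimal.
\end{thm}

Theorem \ref{smooth} needs no assumption on the exponent or on monotonicity. It applies in particular to analytic cocycles. We do not decide whether an analytic cocycle of non-zero degree can be non-minimal when $\beta(\alpha)=0$.

The question also has a negative answer for any number of frequencies.

\begin{cor}\label{tori}
Over every minimal translation of $\T^m$, every non-trivial homotopy class of maps $\T^m\to\SL$ contains a cocycle with non-minimal projective action. If the translation is Diophantine, the cocycle may be taken $C^\infty$.
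\end{cor}

Theorem \ref{example} is proved in section \ref{SecExample}, after the preliminaries of section \ref{SecPrelim}. The construction belongs to the family of inductive schemes begun by Young \cite{Yo}. The idea of forcing finite-time stable and unstable directions to agree on small intervals comes from the work of Wang and You on discontinuity of the exponent \cite{WY}. Theorems \ref{holder} and \ref{smooth} are proved in section \ref{SecMinimal}. The second uses polynomial approximation at small scales, in the spirit of Yomdin \cite{Yom}, and a simple form of the avalanche principle \cite{GS}. Section \ref{SecCons} describes the dynamics of the examples and proves Corollary \ref{tori}.

\begin{notation}
The iterates of a cocycle are $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$ and $A_{-n}(x)=A_n(x-n\alpha)^{-1}$. If $W$ is an interval, $kW$ is the concentric interval of length $k|W|$. The letters $c$ and $C$ denote positive constants which may change from line to line.
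\end{notation}

\section{Exponents, rotations and polynomials}\label{SecPrelim}

This section collects the standard facts that we use, together with two elementary propositions whose proofs are deferred to the appendices.

The Lyapunov exponent is $L=\lim\frac1n\int\log\|A_n\|$. For each $\eps>0$ there is $C$ such that $\|A_n(x)\|\le Ce^{(L+\eps)n}$ for all $x$ and all $n\ge0$ \cite{Fu}. If $L>0$, the theorem of Oseledets gives invariant measurable directions $E^u(x)\ne E^s(x)$ for almost every $x$. Every direction other than $E^s(x)$ is forward asymptotic to $E^u$, and every direction other than $E^u(x)$ is backward asymptotic to $E^s$. Every $F$-invariant probability measure projects to Lebesgue measure and is carried by these two graphs.

By a \emph{denominator} we mean the denominator $q$ of a convergent of $\alpha$. If $q^+$ is the next one, then $\beta(\alpha)=\limsup(\log q^+)/q$. Any $q$ consecutive points of an orbit of the rotation are $1/(2q)$-separated, and lie within $1/q$ of the successive points of an orbit of the corresponding rational rotation. Hence
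\begin{equation}\label{count}
\text{an interval of length $l$ contains between $lq-3$ and $2lq+1$ of them.}
\end{equation}
The following choice of scales is made in Appendix \ref{AppScales}.

\begin{prop}\label{scales}
There are denominators $q_0<q_1<\cdots$, with $q_0$ as large as we wish, and integers $T_n$, with the following properties. Put
\[
w_n=q_n^{-3/2},\qquad J_n=[-w_n,w_n],\qquad m_n=T_{n+1}-T_n.
\]
\begin{enumerate}
\item $q_{n+1}\ge q_n^2$ and $\limsup(\log q_{n+1})/q_n\le2\beta(\alpha)$.
\item $q_n/100\le T_n\le q_n/50$, and $\|m_n\alpha\|\le w_{n-1}/4$ for $n\ge1$.
\item The intervals $J_n+(im_n+j)\alpha$, where $|i|\le1$ and $|j|\le q_n/3$, are pairwise disjoint in $\T$.
\end{enumerate}
\end{prop}

A scalar or matrix polynomial $P\neq0$ of degree at most $D$ satisfies the inequalities of Markov and Remez \cite{BE}: for every interval $W$,
\[
\sup_W|P'|\le\frac{C}{|W|}\sup_W|P|,\qquad
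\Big|\Big\{x\in W:|P(x)|\le\eps^D\sup_{5W}|P|\Big\}\Big|\le C\eps|W|,
\]
where $C$ depends only on $D$. We need two further properties, proved in Appendix \ref{AppPoly}. \emph{Logarithmic measure} means the measure $dt/t$ on $(0,\infty)$.

\begin{prop}\label{poly}
Fix $D$, $R>1$ and $\eps>0$.
\begin{enumerate}
\item Let $\Psi:\R\to\R^2$ be a non-zero polynomial of degree at most $D$. The set of $t>0$ for which the lines through $\Psi(t)$ and $\Psi(-t)$ make an angle at least $\eps$ has logarithmic measure at most $C(D,\eps)$.
\item Let $f$ be a quotient of real polynomials of degree at most $D$. Suppose that $R^{-1}\le|f|\le R$ at all points of $[\rho_1,\rho_2]\subset(0,\infty)$ lying in some coset of $h\Z$. If $h/\rho_1>0$ is small enough in terms of $D,R,\eps$, then $f$ has constant sign on $[\rho_1,\rho_2]$ outside a set of logarithmic measure at most $\eps$.
\end{enumerate}
\end{prop}

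\section{Non-minimal cocycles}\label{SecExample}

In this section we prove Theorem \ref{example}. Cocycles take values in $\PSL$, and
\[
\Delta(g)=\begin{pmatrix}e^{g/2}&0\\0&e^{-g/2}\end{pmatrix},\qquad
U(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}.
\]
Fix $\Lambda\ge1$, and take the scales of Proposition \ref{scales} with $q_0$ large in terms of $\Lambda$. We construct smooth cocycles
\begin{equation}\label{form}
A^{(n)}(x)=Z_n(x+\alpha)\,\Delta(g_n(x))\,M_n(x)\,Z_n(x)^{-1},
\end{equation}
where $Z_n(x)\in\SL$ has non-negative entries and $M_n$ is the identity outside $J_n$.

\begin{remark}
Here is an informal description. The columns of $Z_n$ span a cone field in the positive quadrant, which is invariant except over $J_n$. All of the degree is carried by $M_n$. To pass from $J_n$ to $J_{n+1}$, we narrow both the cone arriving over $J_n$ and the cone leaving it. This requires changing the cocycle $T_n$ steps earlier and $T_n$ steps later. The change is comparable to the width of the cone at those places, so it is small if the cone there is very thin. The operation itself produces much thinner cones. We therefore carry it out on two auxiliary intervals as well, to prepare the thin cones needed at the next step.
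\end{remark}

\subsection{The twist}

For $u<s<u+\pi$, let
\[
\Phi(u,s)=\frac1{\sqrt{\sin(s-u)}}\begin{pmatrix}\cos u&\cos s\\ \sin u&\sin s\end{pmatrix}.
\]
If $u\le u'<s'\le s$, the matrix
\begin{equation}\label{nest}
\Phi(u,s)^{-1}\Phi(u',s')=\frac1{\sqrt{\sin(s-u)\sin(s'-u')}}
\begin{pmatrix}\sin(s-u')&\sin(s-s')\\ \sin(u'-u)&\sin(s'-u)\end{pmatrix}
\end{equation}
has non-negative entries.

Choose smooth non-decreasing functions $\phi_1,\phi_2:\R\to[0,\pi/2]$ such that $\phi_2$ rises from $0$ to $\pi/2$ on $[-1/2,-1/4]$ and $\phi_1$ does so on $[1/4,1/2]$. For $\pi/12\le\eta\le\pi/6$, put
\[
X^-(t,\eta)=\Phi(\phi_1(t)-\eta,\phi_2(t)+\eta),\quad
X^+(t,\eta)=\Phi(-\phi_2(t)-\eta,-\phi_1(t)+\eta),
\]
and $M(t,\eta)=X^+(t,\eta)^{-1}X^-(t,\eta)$. Then $M=I$ for $t\le-1/2$ and $M=-I$ for $t\ge1/2$. In between, $X^-$ turns by $\pi/2$ and $X^+$ by $-\pi/2$, so $M$ turns by $\pi$. Let $\eta_n=\pi(1+2^{-n})/12$, and define $M_n(x)=M(x/w_n,\eta_n)$ on $J_n$. Extended by the identity, $M_n$ is a smooth loop in $\PSL$ homotopic to the rotation by $\pi x$.

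Fix a smooth function $\kappa:\R\to[0,1]$ which equals $1$ on $[-1/2,1/2]$, is positive exactly on $(-1,1)$, and equals $e^{-1/(1-|t|)}$ near the ends of that interval. For $x\in J_n$, put
\[
\eta(x)=\eta_n-(\eta_n-\eta_{n+1})\kappa(x/w_n),\qquad
Q^\pm(x)=X^\pm(x/w_n,\eta_n)^{-1}X^\pm(x/w_{n+1},\eta(x)).
\]
Let $\cJ_n=J_n\cup(J_n+m_n\alpha)\cup(J_n-m_n\alpha)$. On the two auxiliary intervals, define $Q^+=Q^-$ by the translates of the same formulas, with $\phi_1$ and $\phi_2$ replaced by $0$. The middle half of each of the three intervals is its \emph{core}, and the rest is its \emph{collar}. We write $\kappa_n$ for the function on $\cJ_n$ given by $\kappa(\cdot/w_n)$ and its translates.

\begin{lemma}\label{twist}
The maps $Q^\pm$ extend smoothly by the identity, and $M_{n+1}=(Q^+)^{-1}M_nQ^-$. Their diagonal entries lie in $[1/2,2]$. Each off-diagonal entry has the form $\kappa_nf$ with $c2^{-n}\le f\le2$. The $j$-th derivatives of $f$ and of the diagonal entries are $O(w_{n+1}^{-j})$, and are $O(w_n^{-j})$ on the collars.
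\end{lemma}

\begin{proof}
On $J_n$ the product is $M(x/w_{n+1},\eta(x))$. This equals $M_{n+1}(x)$, since $\eta(x)=\eta_{n+1}$ on $J_{n+1}$. Elsewhere both sides are the identity.

We have $\phi_1(x/w_{n+1})\ge\phi_1(x/w_n)$ and $\phi_2(x/w_{n+1})\le\phi_2(x/w_n)$, with equality on the collar. So \eqref{nest} applies, and $\pi/6\le s'-u'\le s-u\le5\pi/6$. The differences $u'-u$ and $s-s'$ equal $(\eta_n-\eta_{n+1})\kappa_n$ on the collars and lie in $[\eta_n-\eta_{n+1},2\pi/3]$ on the cores. The estimates follow.
\end{proof}

\subsection{The inductive step}

Let $a$ and $b$ be the sums of the entries in the first and second columns of $Z_n$. Non-negativity gives $ab\ge\det Z_n=1$. We start with $Z_0=I$, $g_0=\Lambda$ and $q_{-1}=0$, and maintain three properties.
\begin{enumerate}
\item[I.] $Z_n$ has non-negative entries and $a,b\le e^{\Lambda q_{n-1}}$.
\item[II.] For $k<n$, the function $g_{k+1}-g_k$ is bounded by $\Lambda q_k$ in absolute value and is supported on six intervals of length $2w_k$.
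\item[III.] If $n\ge1$, then $ab\ge e^{\Lambda q_{n-1}/300}$ on $\frac12J_{n-1}\pm T_n\alpha$.
\end{enumerate}
Suppose they hold for $n$. We drop the index $n$ from $Z,g,q,T,A^{(n)}$ and use primes for the objects of step $n+1$. Put $N=\lfloor q/4\rfloor$ and $H=e^{\Lambda q_{n-1}}\le e^{\Lambda\sqrt q}$, so that $a,b\in[H^{-1},H]$. By II and \eqref{count}, along any $q$ consecutive points of an orbit,
\begin{equation}\label{birkhoff}
\sum|g-\Lambda|\le\sum_{k<n}6\Lambda q_k\cdot5w_kq\le\Lambda q/1000.
\end{equation}

We change $Z$ and $g$ only on the sets $\cJ_n+j\alpha$ with $|j|\le N+1$. These are disjoint, and $M_n$ is the identity on them for $j\neq0$.

\medskip\noindent\emph{The past.}
For $x\in\cJ_n$ write
\[
Q=Q^-(x),\qquad x_j=x-j\alpha,\qquad G_j=\sum_{i=1}^jg(x_i),\qquad G=G_T.
\]
With $a$ and $b$ evaluated at $x_T$, set
\begin{equation}\label{zeta}
\zeta=\frac{b\,Q_{21}}{a\,Q_{11}}\,e^G,\qquad p=(1+\zeta)Q_{11},\qquad
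\xi=(1+\zeta)^2Q_{11}Q_{12}e^{-G}+\frac ba\,\zeta.
\end{equation}
Define $g'(x_{T+1})=g(x_{T+1})-2\log p$ and
\begin{equation}\label{newZ}
Z'(x_j)=\begin{cases}
Z(x_j)\,\Delta(-G_j)\,Q\,\Delta(G_j),&0\le j\le T,\\
Z(x_j)\,U(\xi e^{G-G_j}),&T<j\le N.
\end{cases}
\end{equation}

\noindent\emph{The future.}
We apply the same construction to the inverse cocycle, with the two coordinates exchanged. Explicitly, take $Q=Q^+(x)$, $x_j=x+j\alpha$ and $G_j=\sum_{i=0}^{j-1}g(x_i)$. In \eqref{zeta}, exchange $a$ with $b$ and the index $1$ with $2$. Multiply $Z(x_j)$ on the right by $\Delta(G_j)Q\Delta(-G_j)$ for $1\le j\le T$, and by the transpose of $U(\xi e^{G-G_j})$ for $T<j\le N$. Subtract $2\log p$ from $g(x_T)$.

\medskip
Everywhere else $Z'=Z$ and $g'=g$. The new maps are smooth, and they define $A'$ by \eqref{form}.

\begin{lemma}\label{change}
We have $A'=A$ on $\cJ_n$. In the past of $x\in\cJ_n$, the cocycle changes only at $x_{T+1}$ and $x_{N+1}$, where it is multiplied on the left by, respectively,
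\begin{equation}\label{factors}
I-\frac{\zeta}{(1+\zeta)ab}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}
\qquad\text{and}\qquad
Z(x_N)\,U(\xi e^{G-G_N})\,Z(x_N)^{-1}.
\end{equation}
The symmetric statement holds for $A^{-1}$ in the future, and there are no other changes.
\end{lemma}

\begin{proof}
On $\cJ_n$ we have $Z'(x)=Z(x)Q^-$ and $Z'(x+\alpha)\Delta(g)=Z(x+\alpha)\Delta(g)Q^+$. Lemma \ref{twist} then gives $A'=A$. At $x_j$ with $j\ne T+1,N+1$, the new factors in \eqref{form} cancel. At $x_{N+1}$ the claim follows from $\Delta(g)U(\xi)=U(e^g\xi)\Delta(g)$ and $Z'(x_{N+1})=Z(x_{N+1})$.

At $x_{T+1}$ the same identity shows that the factor is $Z(x_T)PZ(x_T)^{-1}$, where, with $\tau=\zeta/(1+\zeta)$,
\[
P=\begin{pmatrix}Q_{11}&Q_{12}e^{-G}\\Q_{21}e^G&Q_{22}\end{pmatrix}
\begin{pmatrix}p^{-1}&0\\0&p\end{pmatrix}U(-\xi)
=\begin{pmatrix}1-\tau&-\tau b/a\\ \tau a/b&1+\tau\end{pmatrix}.
\]
Three of the entries are read from \eqref{zeta}, and the last from $\det P=1$. Thus $P=I-\frac{\tau}{ab}\binom{b}{-a}(a\ \ b)$. Finally, $Z\binom{b}{-a}=\binom{1}{-1}$ and $(a\ \ b)Z^{-1}=(1\ \ 1)$.
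\end{proof}

We now verify I--III at step $n+1$. Here and below, it is enough by symmetry to treat the past. By \eqref{birkhoff},
\[
\Lambda q/200\le G\le\Lambda q/40,\qquad G_N\ge\Lambda q/5.
\]
Moreover $|G_j|\le\Lambda q/40$ for $j\le T$, and $G-G_j\le\Lambda q/1000$ for $j>T$. Lemma \ref{twist} gives
\begin{equation}\label{upper}
\zeta\le4\kappa_nH^2e^G,\qquad \xi\le C\kappa_nH^4e^G.
\end{equation}
As $q_0$ is large, the new column sums are at most $e^{\Lambda q}$, and $|2\log p|\le\Lambda q$. This proves I and II. On the cores,
\begin{equation}\label{lower}
\zeta\ge c2^{-n}H^{-2}e^G\ge e^{\Lambda q/300}.
\end{equation}
At $x_T$ we have $a'=Q_{11}(1+\zeta)a$ and $b'\ge Q_{22}b$. Since $Q_{11}Q_{22}\ge1$, it follows that $a'b'\ge\zeta$. As $x$ runs over the core of $J_n-m_n\alpha$, the point $x_T$ runs over $\frac12J_n-T_{n+1}\alpha$. The future of $J_n+m_n\alpha$ gives the other interval in III, and the induction is complete.

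\subsection{Convergence}

Fix an integer $r\ge0$. From now on constants may depend on $r$ and $\Lambda$. The construction itself does not depend on $r$.

\begin{lemma}\label{size}
For $n\ge1$, the factors \eqref{factors} differ from the identity in the $C^r$ norm by at most $C(\eps_{n-1}+\eps_n)$, where $\eps_n=q_{n+1}^{4r}e^{-\Lambda q_n/300}$.
\end{lemma}

\begin{proof}
Let $f$ be a positive function, or a nowhere zero vector function with non-negative entries. Let $\lambda(f)$ be the least $\lambda\ge1$ such that $|f^{(j)}|\le\lambda^j|f|$ for $1\le j\le r$, using the $\ell^1$ norm for vectors. The rules of differentiation give
\begin{gather*}
\lambda(f_0f_1)\le\lambda(f_0)+\lambda(f_1),\qquad\lambda(1/f)\le C\lambda(f),\\
\lambda(f_0+f_1)\le\max(\lambda(f_0),\lambda(f_1)).
\end{gather*}
We need one more rule, for the cutoff. Near $\pm1$, with $z=1/(1-|t|)$, we have $|\kappa^{(j)}|\le Cz^{2j}e^{-z}$. Considering separately $z\le2\Lambda q$ and $z>2\Lambda q$, we find that $|\kappa^{(j)}|\le Cq^{2j}(\kappa+e^{-\Lambda q})$ everywhere. Therefore, if $|f_1|\le e^{\Lambda q}|f_0|$, then
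\begin{equation}\label{cutoff}
\lambda(f_0+\kappa_nf_1)\le C\big(\lambda(f_0)+\lambda(f_1)+q^2/w_n\big).
\end{equation}

Let $\lambda_n$ be the largest value of $\lambda$ for $e^{g_n}$ and the two columns of $Z_n$. Then $\lambda(a),\lambda(b)\le\lambda_n$ and $\lambda(e^{\pm G_j})\le Cq\lambda_n$. The functions $1+\zeta$, $\xi/\kappa_n$, $e^{g'}$ and the columns of $Z'$ are obtained from these, and from the positive functions in Lemma \ref{twist}, by a bounded number of the four operations above. The hypothesis of \eqref{cutoff} holds each time, by \eqref{upper} and the bounds on $G_j$. So all of them satisfy
\[
\lambda\le C(q\lambda_n+q^2/w_{n+1}),\qquad\text{and}\qquad
\lambda\le C(q\lambda_n+q^2/w_n)\ \text{ over the collars}.
\]
In particular $\lambda_{n+1}\le C(q_n\lambda_n+q_{n+1}^{5/2})$. Since $q_{n+1}\ge q_n^2$, this gives $\lambda_n=O(q_n^3)$. The two bounds displayed are thus $O(q_{n+1}^3)$ and $O(q_n^4)$.

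The coefficient in the first factor is
\[
\frac1{ab}-\frac1{(1+\zeta)ab}.
\]
By Proposition \ref{scales}(2), $\cJ_n\subset\frac12J_{n-1}$, so III applies at $x_T$. Hence the first term has $C^r$ norm at most $C\eps_{n-1}$, and so does the second term over the collars. Over the cores, \eqref{lower} bounds the $C^r$ norm of the second term by $C\eps_n$.

The second factor differs from the identity by $\xi e^{G-G_N}$ times a matrix which is quadratic in the entries of $Z(x_N)$. By \eqref{upper}, the $C^r$ norm of this difference is at most
\[
Cq_{n+1}^{3r}H^6e^{2G-G_N}\le Cq_{n+1}^{3r}e^{-\Lambda q/10}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
We may assume that $r$ is an integer or $\infty$. For $r=0$, the series $\sum\eps_n$ converges for every $\alpha$. By Proposition \ref{scales}(1), it converges for a finite $r\ge1$ whenever $\Lambda>2400\,r\beta(\alpha)$. If $\beta(\alpha)=0$, then $\Lambda=1$ serves for all $r$ at once. In each case Lemmas \ref{change} and \ref{size} show that $A^{(n)}$ converges in $C^r$ to a cocycle $A^{(\infty)}$.

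The loop $Z_n$ is null-homotopic, since its first column stays in the positive quadrant. So $A^{(n)}$ is homotopic to $M_n$, and $A^{(\infty)}$ is homotopic to the rotation by $\pi x$.

Fix $k$. For large $n$, there is $x$ such that $x+j\alpha\notin J_n$ for all $|j|\le k$. By \eqref{form}, the first columns of the matrices $Z_n(x+j\alpha)$ define an orbit segment of $A^{(n)}$ in $\T\times[0,\pi/2]$. This set is compact. Letting $n\to\infty$, and then $k\to\infty$, we obtain a full orbit of $A^{(\infty)}$ in it.
\end{proof}

\subsection{Finite covers}\label{covers}

We deduce the existence part of Theorem \ref{main}. Since $\beta(2d\alpha)\le2|d|\beta(\alpha)$, Theorem \ref{example} applies to the frequency $2d\alpha$. Lift the resulting cocycle to a map $A^{(\infty)}:\R\to\SL$, which has period $2$. Then $A(x)=A^{(\infty)}(2dx)$ is a cocycle of degree $d$ over $\alpha$. The map $(x,y)\mapsto(2dx,y)$ semiconjugates the two projective actions, so $A$ also has an orbit in $\T\times[0,\pi/2]$. That orbit is not dense.

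\section{Minimality at Liouville frequencies}\label{SecMinimal}

Throughout this section $A$ has degree $d\ne0$, and we suppose, for a contradiction, that $K$ is a non-empty proper compact invariant set of $F$.

Lift the action of $A(x)$ on $\PP$ to homeomorphisms $\tilde A(x)$ of $\R$, continuously in $x\in\R$. They commute with translation by $\pi$, and the corresponding iterates satisfy $\tilde A_q(x+1)=\tilde A_q(x)+2\pi dq$. If a lift of a matrix has translation number $\theta\notin\pi\Z$, then the matrix is elliptic with trace $\pm2\cos\theta$. We fix the angle
\[
\vartheta=\pi(\sqrt5-1)/2.
\]
Any $n$ consecutive points of an orbit of the rotation of $\PP$ by $\vartheta$ are $C/n$-dense. For an integer $q\ge1$, let $h$ be the difference between $q\alpha$ and the nearest integer.

\subsection{The H\"older case}

\begin{lemma}\label{elliptic}
If $\mu$ is large, there are no $x$ and $q$ such that $|h|\le\mu^{-3}$,
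\[
\|A_q(x)\|\le\mu,\qquad\big||\tr A_q(x)|-2|\cos\vartheta|\big|\le\mu^{-4},
\]
and $\|A_q(x+mh)-A_q(x)\|\le\mu^{-5}$ for $0\le m\le\mu^2$.
\end{lemma}

\begin{proof}
Otherwise $A_q(x)$ is conjugate to a rotation by a matrix $P\in\SL$ with $\|P\|^2\le C\mu$. In the new coordinates each $A_q(x+mh)$ acts on $\PP$ as the same rotation by $\pm\vartheta$, up to an error $O(\mu^{-4})$. Take $(x,y)\in K$. The directions of its first $\mu^2$ iterates under $F^q$ are $O(\mu^{-2})$-dense in the new coordinates, and hence $O(\mu^{-1})$-dense in the old ones. Their base points lie within $\mu^{-1}$ of $x$. If this happened for arbitrarily large $\mu$, then $K$ would contain a whole fibre, and would therefore be the whole torus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Choose $L'$ with $L<L'<\gamma\beta(\alpha)/8$, and put $\mu=e^{L'q}$. For large $q$, the uniform bound of section \ref{SecPrelim} and a telescoping sum show that both the norm and the H\"older constant of $A_q$ are at most $\mu$. There are arbitrarily large $q$ with $|h|^\gamma\le\mu^{-8}$. For these, and for $0\le m\le\mu^2$,
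\[
\|A_q(x+mh)-A_q(x)\|\le\mu\,(\mu^2|h|)^\gamma\le\mu^{-5}.
\]
The translation number of $\tilde A_q(x)$ is continuous in $x$ and takes all real values, so it equals $\vartheta$ for some $x$. This contradicts Lemma \ref{elliptic}.
\end{proof}

\subsection{The smooth case}

Now let $A$ be $C^\infty$ and $\beta(\alpha)>0$. By Theorem \ref{holder}, we may assume that $L>0$.

Let $\Gamma(x)$ be the open, positively oriented arc from $E^s(x)$ to $E^u(x)$. The complement of $K$ is open and non-empty. After conjugating $A$ by a reflection if necessary, we may therefore assume that
\begin{equation}\label{orient}
\{x\}\times\Gamma(x)\not\subset K\quad\text{for a set of $x$ of positive measure.}
\end{equation}
Fix $0<\delta<\beta(\alpha)/100$ and put $\mu=e^{\delta q}$. We let $q\to\infty$ along a sequence for which $|h|\le\mu^{-100}$. After reversing the orientation of $\T$ if necessary, we may take $h>0$. Constants do not depend on $q$, and all terms $o(1)$ are uniform.

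\begin{remark}
The matrix $A_q(x)$ may now be elliptic only on intervals much shorter than $h$, so that orbits step over them. We first find a point $x_0$ across which the rotation of $A_q$ jumps by a multiple of $\pi$. On one side of $x_0$, the orbits of $K$ are shadowed by a family which is polynomial in $x$. We continue this family to the other side. Comparing the two sides forces the family to enter the arcs $\Gamma(x)$, and this turns out to be incompatible with \eqref{orient}.
\end{remark}

Smoothness is used only in the following way. For each $k$, the $k$-th derivative of $A_n$ is bounded by $C_k|n|^k\|A\|_{C^0}^{|n|}$, while $|A_nv|\ge\|A\|_{C^0}^{-|n|}|v|$. By Taylor's formula, for every $\ell$ there is $D$ such that, on any interval of length $10/\mu$, each $A_n$ with $|n|\le\ell q$ has a polynomial approximation $A_n^\flat$ of degree at most $D$ with
\begin{equation}\label{taylor}
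|A_n^\flat v-A_nv|\le\mu^{-200}|A_nv|\qquad\text{for all }v\in\R^2.
\end{equation}

Write $B=A_q$, $\tilde B=\tilde A_q$ and $N=\lfloor\mu^5\rfloor$. Define the mean rotation
\[
\Omega(x)=\frac1N\,\tilde B(x+(N-1)h)\circ\cdots\circ\tilde B(x)(0).
\]
It is continuous and satisfies $\Omega(x+1)=\Omega(x)+2\pi dq$. So $E=\Omega^{-1}(\vartheta)$ is a compact subset of $\R$, and $\Omega-\vartheta$ has opposite signs near $+\infty$ and $-\infty$.

\begin{lemma}\label{calm}
Let $W$ be an interval with $\mu^{-2}\le|W|\le\mu^{-1}$ on which $\|A_{2q}\|\le2\sqrt\mu\,\|B\|$. Then $3W$ is disjoint from $E$.
\end{lemma}

\begin{proof}
We first find $j\in[0,q]$ such that $B_j=A_q(\cdot+j\alpha)$ has norm at most $\mu$ on $5W$. Consider the $O(q^2)$ functions $\|A_{i'-i}(\cdot+i\alpha)\|$, where $0\le i\le i'\le2q$. By \eqref{taylor} and the Remez inequality, there is $x\in W$ such that each of them is at least $q^{-C}$ times its supremum over $5W$, both at $x$ and at $x+h$.

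Let $z_i=A_i(x)^{-1}\cdot\sqrt{-1}$ in the hyperbolic upper half-plane. Then $\dist(z_i,z_{i'})=2\log\|A_{i'-i}(x+i\alpha)\|$, and so
\[
\dist(z_{i+q},z_{i'+q})=\dist(z_i,z_{i'})+O(\log q)\qquad(0\le i,i'\le q).
\]
The broken geodesic $z_0,\dots,z_q$ has length $O(q)$. It therefore passes within $O(\log q)$ of every point of the segment $[z_0,z_q]$ \cite[III.H.1.6]{BH}. Choose $z_j$ within this distance of the midpoint. By the last display and the thinness of triangles, $z_{j+q}$ is within $O(\log q)$ of the midpoint of $[z_q,z_{2q}]$.

Put $l=\dist(z_0,z_q)$. By hypothesis $\dist(z_0,z_{2q})\le l+\log\mu+O(1)$. Hence the two segments issuing from $z_q$ stay a bounded distance apart for a length at least $(l-\log\mu)/2-O(\log q)$, and their midpoints are within $\log\mu+O(\log q)$ of each other. Thus $\|B_j(x)\|\le q^C\sqrt\mu$. By the choice of $x$, we have $\|B_j\|\le\mu$ on $5W$.

Now suppose that $x$ is any point of $E\cap3W$. Markov's inequality gives $\|B_j(x')-B_j(x)\|\le\mu^{-90}$ for $x'\in[x,x+Nh]$. The maps
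\[
\tilde B_j(x')=\tilde A_j(x'+h)\circ\tilde B(x')\circ\tilde A_j(x')^{-1}
\]
are continuous lifts of $B_j(x')$. Their product over $x'=x,\dots,x+(N-1)h$ telescopes, and $\tilde A_j(x+Nh)$ differs from $\tilde A_j(x)$ by at most $\pi q$. So this product displaces points by $N\vartheta+O(q)$. Each of its factors lies between $\tilde B_j(x)-\mu^{-88}$ and $\tilde B_j(x)+\mu^{-88}$. It follows that, for some $|s|\le\mu^{-88}$, the translation number of $\tilde B_j(x)+s$ is $\vartheta+O(q/N)$. Hence $|\tr B_j(x)|$ is within $\mu^{-4}$ of $2|\cos\vartheta|$. This contradicts Lemma \ref{elliptic} at the point $x+j\alpha$.
\end{proof}

Call an interval $W$ of length at least $\mu^{-2}$ \emph{hyperbolic} if
\[
\|A_{2q}(x)\|\ge\tfrac12\sqrt\mu\,\|B(x)\|\quad\text{and}\quad\|B(x')-B(x)\|\le\mu^{-1}\|B(x)\|
\]
for all $x,x'\in W$ with $|x-x'|\le Nh$. A \emph{solution} is a sequence of non-zero vectors $v(x)$, indexed by a coset of $h\Z$, with $v(x+h)=B(x)v(x)$. It \emph{grows} at $x$ if $|v(x+h)|\ge|v(x)|$, and \emph{decays} at $x$ otherwise.

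\begin{lemma}\label{hyp}
Let $W$ be hyperbolic. The following hold at points $x\in W$ at distance more than $2Nh$ from its ends.
\begin{enumerate}
\item If $v$ grows at $x$, then $|v(x+2h)|\ge\mu^{1/3}|v(x+h)|$. If $v$ decays at $x$, then $|v(x-h)|\ge\mu^{1/3}|v(x)|$.
\item There is an integer $k(W)$ such that $\Omega(x)=\pi k(W)+o(1)$. Moreover, $\tilde B(x)\theta-\theta=\pi k(W)+o(1)$ whenever $\theta$ is the angle at $x$ of a solution which grows at $x-h$ or decays at $x+h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s(x)$ and $u(x)$ be the directions most contracted by $B(x)$ and by $B(x-h)^{-1}$. Put $a=\|B(x)\|$. Since $A_{2q}(x)=B(x+h)B(x)$, we have $a\ge c\sqrt\mu$, and the sine of the angle between $u(x+h)$ and $s(x+h)$ is at least $c\sqrt\mu/a$. If $v$ grows at $x$, the sine of the angle between $v(x+h)$ and $u(x+h)$ is at most $1/a$. So $B(x+h)$ expands $v(x+h)$ by at least $c\sqrt\mu$. The other half of (1) is symmetric.

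The directions at $x$ of solutions growing at $x-h$ form an arc of length $o(1)$ around $u(x)$. By (1), $B(x)$ maps it into the corresponding arc at $x+h$. The direction $u$ is continuous, and varies by $o(1)$ over distances at most $Nh$. So $\tilde B(x)\theta-\theta$ lies in $\pi\Z+o(1)$ on these arcs, and by connectedness it equals $\pi k+o(1)$ for a single integer $k$. A growing solution stays near $u(x)$ for $N$ steps, so $\Omega(x)=\pi k+O(1/N)$. The same argument with $s$ applies to decaying solutions, and the formula for $\Omega$ shows that the two integers agree.
\end{proof}

Given an interval of length $1/\mu$, take the approximations \eqref{taylor} of $B$, $B^{-1}$ and $A_{2q}$ on the concentric interval ten times as long. Let $P_1$ and $P_2$ be the squared Hilbert--Schmidt norms of $B^\flat$ and $A_{2q}^\flat$. Let $\cZ$ be the set of complex roots of those of the polynomials
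\begin{equation}\label{list}
P_1,\qquad P_2-\mu P_1,\qquad|B^\flat e|^2-4,\qquad|(B^{-1})^\flat e|^2-4
\end{equation}
which do not vanish identically, where $e$ ranges over the two coordinate vectors. The cardinality of $\cZ$ is bounded by a constant $k_0$.

Consider an interval $W$ in the domain of these approximations, with $\mu^{-2}\le|W|\le\mu^{-1}$, at distance at least $\mu^{-2}$ from $\cZ$. Then
\begin{equation}\label{dichotomy}
\text{either $W$ is hyperbolic or $3W\cap E=\emptyset$.}
\end{equation}
Indeed, if $P_2\le\mu P_1$ on $W$, then Lemma \ref{calm} applies. Otherwise $P_2>\mu P_1$ throughout $W$, which gives the first condition of hyperbolicity. The second follows from Markov's inequality, since $P_1$ varies by a bounded factor within distance $\mu^{-2}/2$ of any point of $W$.

\begin{lemma}\label{jump}
There are $x_0\in\R$ and $\mu^{-2}\le\rho_1<\rho_2\le\mu^{-1}$, with $\rho_2/\rho_1\ge e^{cq}$, such that the intervals $W_\pm=x_0\pm[\rho_1/2,2\rho_2]$ are hyperbolic and $k(W_+)\ne k(W_-)$. Further, there are unit vectors $e,e'$ with $|Be|>1$ and $|B^{-1}e'|>1$ on $W_+\cup W_-$.
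\end{lemma}

\begin{proof}
By \eqref{dichotomy} and Lemma \ref{hyp}(2), the points of $E$ in an interval of length $1/\mu$ lie within $2\mu^{-2}$ of the corresponding set $\cZ$. So at most $k_0$ of them can be pairwise more than $4\mu^{-2}$ apart.

Put $s_i=\mu^{-2+i/(k_0+2)}$ for $1\le i\le k_0+1$. Cut $E$ at its gaps of length greater than $s_i$, and call the pieces \emph{$i$-clusters}. Each has diameter $O(s_i)$ and consists of at most $k_0$ of the $1$-clusters. Call a cluster \emph{odd} if $\Omega-\vartheta$ has opposite signs in the two adjacent gaps. There is an odd $(k_0+1)$-cluster, and every odd $(i+1)$-cluster contains an odd $i$-cluster. In a nested sequence of $k_0+1$ such clusters, two consecutive ones coincide. Taking $x_0$ in that cluster, we find that for some $i$ the function $\Omega-\vartheta$ has opposite constant signs on the two intervals $x_0\pm[Cs_i,s_{i+1}/2]$.

Now take the set $\cZ$ associated with the interval centred at $x_0$. As it has at most $k_0$ points, we can choose $[\rho_1/4,4\rho_2]\subset[Cs_i,s_{i+1}/2]$, with $\rho_2/\rho_1\ge e^{cq}$, such that the annulus $\rho_1/4\le|z-x_0|\le4\rho_2$ misses $\cZ$. Both $3W_+$ and $3W_-$ contain the point $x_0\in E$. So $W_\pm$ are hyperbolic, by \eqref{dichotomy}. The numbers $\pi k(W_\pm)$ lie on opposite sides of $\vartheta$, and hence differ.

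Finally, for one of the coordinate vectors $e$, the polynomial $P=|B^\flat e|^2-4$ satisfies $P(x_0+\rho_1)\ge c\mu$. It has no roots in the annulus, so $|P(x_0-\rho_1)|\ge c\mu$ as well. Since $P\ge-4$, it is positive at both points, and therefore on $W_+\cup W_-$. The vector $e'$ is found in the same way.
\end{proof}

Let $\sigma\in\{+,-\}$ be the sign for which $k(W_\sigma)>k(W_{-\sigma})$.

\begin{lemma}\label{family}
After shrinking $[\rho_1,\rho_2]$ and $c$, there are real numbers $\theta_j(t)$, for $0\le j\le q$ and $\rho_1\le|t|\le\rho_2$, with the following properties.
\begin{enumerate}
\item $\theta_{j+1}(t)=\tilde A(x_0+\sigma t+j\alpha)\,\theta_j(t)$.
\item Modulo $\pi$, each $\theta_j$ is within $o(1)$ of the direction of a polynomial map $\Psi_j:\R\to\R^2$ of degree bounded independently of $q$.
\item For positive $t$ in a certain coset of $h\Z$, the point $(x_0+j\alpha,\theta_j(t))$ is within $o(1)$ of $K$.
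\item The differences $d_j(t)=\theta_j(t)-\theta_j(-t)$ satisfy $d_q(t)-d_0(t)\ge\pi-o(1)$ for $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
An orbit of $F^q$ in $K$ defines a solution $v$. By Lemma \ref{hyp}(1), away from the ends of $W_\sigma$ it decays up to some point and grows from then on. Shrinking $[\rho_1,\rho_2]$, while keeping an exponential ratio, we may assume that $v$ grows throughout $W_\sigma$ or decays throughout $W_\sigma$.

Let $\ell\ge2$ be a large constant integer, and write $x=x_0+\sigma t$. Let $\theta_0(t)$ be an angle of $A_{\ell q}(x-\ell h)e$ in the first case, and of $A_{-\ell q}(x+\ell h)e'$ in the second. Define $\theta_j$ by (1). Then (2) follows from \eqref{taylor}, and (4) from Lemma \ref{hyp}.

For (3), consider the first case. Two solutions which have unit length and grow at $x-\ell h$ both have length at least $\mu^{(\ell-1)/3}$ at $x$. Their determinant is constant, so the sine of the angle between them at $x$ is at most $\mu^{-2(\ell-1)/3}$. In the next $q$ iterates of $F$, this increases by a factor at most $\|A\|_{C^0}^{2q}$. It remains $o(1)$ if $\ell$ is large. In the second case, normalize at $x+\ell h$ instead.
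\end{proof}

\subsection{A limit measure}

\begin{proof}[Proof of Theorem \ref{smooth}]
Let $F$ act diagonally on the locally compact space
\[
X=\{(x,y,y',y'')\in\T\times\PP^3:\ y\ne y'\}.
\]
Let $t$ and $t'$ be independent random points of $[\rho_1,\rho_2]$, distributed according to normalized logarithmic measure. Let $\nu_q$ be the restriction to $X$ of the sum, over $0\le j<q$, of the laws of
\[
\big(x_0+j\alpha,\ \theta_j(t),\ \theta_j(-t),\ \theta_j(t')\big).
\]
Since $\log(\rho_2/\rho_1)\ge cq$, Proposition \ref{poly}(1) gives, for each $\eps>0$ and large $q$,
\begin{equation}\label{rare}
\operatorname{Prob}\big(\dist(d_j(t),\pi\Z)\ge\eps\big)\le C_\eps/q.
\end{equation}
So the $\nu_q$ are bounded on compact sets, and a subsequence converges vaguely to a Radon measure $\nu$. The map $F$ sends the $j$-th random point to within $o(1)$ of the next one. Together with \eqref{rare}, which also controls the terms $j=0$ and $j=q$, this shows that $\nu$ is invariant.

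Passing to a further subsequence, the averages of the laws of $(x_0+j\alpha,\theta_j(t'))$ converge to an invariant probability measure on $\T\times\PP$. By \eqref{rare} and independence, the restriction of $\nu$ to a compact set has $(x,y'')$-marginal bounded by a multiple of that measure. Thus Lebesgue null sets of $x$ are $\nu$-null, and
\begin{equation}\label{reference}
y''\in\{E^u(x),E^s(x)\}\qquad\text{$\nu$-almost everywhere.}
\end{equation}

Let $S\subset X$ be the open set of points such that $y\ne y''$ and each of the two open arcs bounded by $y$ and $y''$ contains a direction $z$ with $(x,z)\notin K$. We prove three claims, which together are contradictory.

\medskip\noindent\textbf{Claim 1.} \emph{$\nu(S)=0$.}

Each point of $S$ has a relatively compact open neighbourhood $O$ for which there are fixed directions $z_1,z_2$ with the following property. At all points of $O$, the directions $z_1,z_2$ separate $y$ from $y''$ and stay a definite distance from both, and the points $(x,z_i)$ stay a definite distance from $K$.

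Suppose $x_0+j\alpha$ lies in the projection of $O$. Represent $z_1,z_2$ by unit vectors and put $f=\det(\Psi_j,z_1)/\det(\Psi_j,z_2)$. By Lemma \ref{family}(3), $|f|$ is bounded away from $0$ and $\infty$ on a coset of $h\Z$ in $[\rho_1,\rho_2]$. By Proposition \ref{poly}(2), $f$ has constant sign outside a set of probability $o(1/q)$. If the $j$-th random point lies in $O$, then $f(t)$ and $f(t')$ have opposite signs. Summing over $j$ gives $\nu_q(O)\to0$, so $\nu(O)=0$.

\medskip\noindent\textbf{Claim 2.} \emph{Almost every point with $y\in\Gamma(x)$ lies in $S$.}

By \eqref{orient}, there are $\eps>0$ and a set $\mathcal G\subset\T$ of positive measure such that, for $x\in\mathcal G$, some $z\in\Gamma(x)$ satisfies $(x,z)\notin K$, with $z$, $E^u(x)$ and $E^s(x)$ pairwise $\eps$-separated. Almost every $x$ visits $\mathcal G$ infinitely often in both directions of time. Along the forward visits, any compact arc not containing $E^s(x)$ shrinks to $E^u$. Along the backward visits, any compact arc not containing $E^u(x)$ shrinks to $E^s$.

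Hence, if $y\in\Gamma(x)$, each of the two components of $\Gamma(x)\setminus\{y\}$ has an iterate which leaves $K$. By invariance of $K$, each of them contains a direction $z$ with $(x,z)\notin K$. By \eqref{reference}, each arc bounded by $y$ and $y''$ contains one of these components.

\medskip\noindent\textbf{Claim 3.} \emph{The set where $y\in\Gamma(x)$ has positive $\nu$-measure.}

Let $\Theta:\R\to\R$ be continuous, non-decreasing, zero near $0$, and such that $\Theta(s+\pi)=\Theta(s)+1$. Define $\hat\Theta$ on $X$ as the value of $\Theta$ at the length of the positive arc from $y'$ to $y$. The function $\chi=\hat\Theta\circ F-\hat\Theta$ is continuous with compact support. Its value at the $j$-th random point differs from $\Theta(d_{j+1})-\Theta(d_j)$ by $o(1)$, and both vanish when $d_j$ is close enough to $\pi\Z$. By \eqref{rare} and Lemma \ref{family}(4), summing over $j$ gives
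\[
\int\chi\,d\nu\ge1.
\]

Split $\nu$ into its conservative and dissipative parts. On the conservative part, the first return map $F_*$ to the support of $\chi$ preserves a finite measure, and $\chi=\hat\Theta\circ F_*-\hat\Theta$ there. So this part contributes zero to the integral.

The dissipative part has a measurable fundamental domain. Compact sets have finite measure, so almost every orbit in this part visits each of them only finitely often. Along such an orbit, the length of the arc from $y'$ to $y$ tends to $0$ or $\pi$ in each direction of time. The sum $\sum_{n\in\Z}\chi\circ F^n$ is the difference of the two limits of $\hat\Theta$. Its integral over the fundamental domain is at least $1$. Therefore, on a set of positive measure, the length tends to $0$ in the past and to $\pi$ in the future.

Take such a point, with $x$ as in Claim 2. The directions $y$ and $y'$ are asymptotic in both directions of time, so the visits to $\mathcal G$ show that neither is $E^u(x)$ or $E^s(x)$. The arc from $y'$ to $y$ does not shrink in the future, so it contains $E^s(x)$. Its complement does not shrink in the past, so it contains $E^u(x)$. The cyclic order is thus $y',E^s(x),y,E^u(x)$, which means that $y\in\Gamma(x)$.
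\end{proof}

Theorem \ref{holder} excludes $C^r$ examples for every $r>0$ when $\beta(\alpha)=\infty$, and Theorem \ref{smooth} excludes $C^\infty$ examples when $\beta(\alpha)>0$. With subsection \ref{covers}, this completes the proof of Theorem \ref{main}.

\section{Dynamical consequences}\label{SecCons}

\subsection{The dynamics of the examples}

\begin{prop}
The cocycles of subsection \ref{covers} have positive Lyapunov exponent. Their projective actions are transitive and have a unique minimal set, which is nowhere dense.
\end{prop}

\begin{proof}
Lift Lebesgue measure to the graph of the direction of the first column $u_n$ of $Z_n$. As $|J_n|\to0$, any limit of these measures is invariant under the projective action of $A^{(\infty)}$. Outside $J_n$, we have $|A^{(n)}(x)u_n(x)|=e^{g_n(x)/2}|u_n(x+\alpha)|$. By I, II and \eqref{birkhoff},
\[
\int\log\frac{|A^{(n)}u_n|}{|u_n|}=\frac12\int g_n+O(w_nq_{n-1})\ge\frac\Lambda3
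\]
for large $n$. Passing to the limit gives $L\ge\Lambda/3$, and the finite cover has the same exponent.

A skew product over an irrational rotation which is homotopic to a non-zero power of a Dehn twist is transitive and has a unique minimal set \cite[\S6.2]{HP}. A proper closed invariant set of a transitive homeomorphism has empty interior.
\end{proof}

\subsection{Several frequencies}

\begin{proof}[Proof of Corollary \ref{tori}]
Let $\alpha\in\R^m$ be the translation vector. A non-trivial homotopy class contains the rotation by $2\pi\langle k,x\rangle$ for some $k\in\Z^m\setminus\{0\}$. The number $2\langle k,\alpha\rangle$ is irrational, and has $\beta=0$ if $\alpha$ is Diophantine. Apply Theorem \ref{example} to it. As in subsection \ref{covers}, the cocycle $A(x)=A^{(\infty)}(2\langle k,x\rangle)$ lies in the given class and has an orbit in $\T^m\times[0,\pi/2]$.
\end{proof}

\appendix

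\section{The choice of scales}\label{AppScales}

We prove Proposition \ref{scales}. The selection of denominators is a simple variant of the one in \cite{AFK}.

Call a denominator $q$ \emph{long} if $q^+\ge q^2$. Call it \emph{admissible} if it is long, or if there is no long denominator in $[q,q^2)$. For every denominator $q'>1$ there is an admissible one in $[q',q'^2)$. Start with a large admissible $q_0$. Given an admissible $q_n$, let $q'$ be the first denominator which is at least $q_n^2$. If $q_n$ is long, then $q'=q_n^+$. If not, the predecessor of $q'$ is not long, so $q'<q_n^4$. Choose $q_{n+1}\in[q',q'^2)$ admissible. Then
\[
q_n^2\le q_{n+1}\le\max(q_n^+,q_n^4)^2,
\]
which gives (1).

Choose any integer $T_0\in[q_0/100,q_0/50]$. Suppose $T_n$ is given, and put $v=w_{n-1}$, or $v=1$ if $n=0$. Both $vq_n$ and $w_nq_{n+1}$ are large. Call an integer $m$ a \emph{candidate} if $T_n+m\in[q_{n+1}/100,q_{n+1}/50]$ and $\|m\alpha\|\le v/4$. Applying \eqref{count} to blocks of $q_n$ consecutive integers, we find at least $vq_{n+1}/800$ candidates.

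Intervals in (3) with the same $i$ are always disjoint, since $2w_n<1/(2q_n)$. So a candidate can violate (3) only if $\|(im-j)\alpha\|\le2w_n$ for some $i\in\{1,2\}$ and $|j|\le q_n$. This forces $\|j\alpha\|\le v$, which by \eqref{count} leaves at most $15vq_n$ values of $j$. For each pair $(i,j)$, \eqref{count} with the denominator $q_{n+1}$ leaves at most $9w_nq_{n+1}$ values of $m$. In all, at most $270\,vq_n^{-1/2}q_{n+1}$ candidates are excluded. If $q_0$ is large, some candidate remains, and we put $T_{n+1}=T_n+m$.\qed

\section{Polynomials at a typical scale}\label{AppPoly}

We prove Proposition \ref{poly}.

For (1), regard $\Psi$ as a complex polynomial, and let $k$ be large in terms of $D$ and $\eps$. If no root has modulus in $[t/k,kt]$, then factoring $\Psi$ gives $\Psi(-t)/\Psi(t)=\pm1+O(D/k)$, and the angle is less than $\eps$. The other values of $t$ have logarithmic measure at most $2D\log k$.

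For (2), let $\mathcal S$ be the set of complex zeros and poles of $f$. It has at most $2D$ points. Let $k\ge10$ be large in terms of $D$ and $R$, and put $\rho=k^{2D+1}h$. Consider a real point $x\in\mathcal S$ in $W=[\rho_1+\rho,\rho_2-\rho]$. For one of the radii $s=k^ih$, $0\le i\le2D$, the annulus $s<|z-x|\le ks$ misses $\mathcal S$. Let $\mathcal S_x$ be the part of $\mathcal S$ in the disc $|z-x|\le s$, and let $m$ be the number of zeros minus the number of poles in that disc, counted with multiplicity.

For $2s\le t\le ks/2$, the quantity $|f(x+t)|\,t^{-m}$ is constant up to a factor depending only on $D$. Compare two points of the given coset, one with $t\in[2s,3s]$ and one with $t\in[ks/2-s,ks/2]$. As $k$ is large, the bounds on $|f|$ force $m=0$. Non-real zeros and poles occur in conjugate pairs, so the real points of $\mathcal S_x$ have even total multiplicity.

Because of the empty annuli, any two of the sets $\mathcal S_x$ are nested or disjoint. Take two points of $W$ outside all the intervals $[x-s,x+s]$. The real zeros and poles between them are partitioned by maximal sets $\mathcal S_x$, so their total multiplicity is even, and $f$ has the same sign at both points. The part of $[\rho_1,\rho_2]$ that we have discarded has logarithmic measure $O(D\rho/\rho_1)$, which is at most $\eps$ when $h/\rho_1$ is small.\qed

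\begin{thebibliography}{BCJL}

\bibitem[AFK]{AFK} A. Avila, B. Fayad and R. Krikorian, A KAM scheme for $\SL$ cocycles with Liouvillean frequencies, \emph{Geom. Funct. Anal.} \textbf{21} (2011), 1001--1019.

\bibitem[AK]{AK} A. Avila and R. Krikorian, Monotonic cocycles, \emph{Invent. Math.} \textbf{202} (2015), 271--331.

\bibitem[BCJL]{BCJL} F. B\'eguin, S. Crovisier, T. J\"ager and F. Le Roux, Denjoy constructions for fibered homeomorphisms of the torus, \emph{Trans. Amer. Math. Soc.} \textbf{361} (2009), 5851--5883.

\bibitem[Bj]{Bj} K. Bjerkl\"ov, Positive Lyapunov exponent and minimality for a class of one-dimensional quasi-periodic Schr\"odinger equations, \emph{Ergodic Theory Dynam. Systems} \textbf{25} (2005), 1015--1045.

\bibitem[BE]{BE} P. Borwein and T. Erd\'elyi, \emph{Polynomials and polynomial inequalities}, Springer, 1995.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

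\bibitem[Fu]{Fu} A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{33} (1997), 797--815.

\bibitem[GS]{GS} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} \textbf{154} (2001), 155--203.

\bibitem[HP]{HP} A. Hammerlindl and R. Potrie, Pointwise partial hyperbolicity in three-dimensional nilmanifolds, \emph{J. Lond. Math. Soc.} \textbf{89} (2014), 853--875.

\bibitem[He]{He} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, \emph{Comment. Math. Helv.} \textbf{58} (1983), 453--502.

\bibitem[J]{Ja} T. J\"ager, Strange non-chaotic attractors in quasiperiodically forced circle maps, \emph{Comm. Math. Phys.} \textbf{289} (2009), 253--289.

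\bibitem[WY]{WY} Y. Wang and J. You, Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles, \emph{Duke Math. J.} \textbf{162} (2013), 2363--2412.

\bibitem[XX]{XX} X. Xia and J. Xu, Minimal acceleration and the topology of premonotonic cocycles, arXiv:2610.37479 (2026).

\bibitem[Yom]{Yom} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} \textbf{57} (1987), 285--300.

\bibitem[You]{Yo} L.-S. Young, Lyapunov exponents for some quasi-periodic cocycles, \emph{Ergodic Theory Dynam. Systems} \textbf{17} (1997), 483--504.

\end{thebibliography}

\end{document}
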